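\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}
\usepackage{enumerate}

\theoremstyle{plain}
  \newtheorem{theorem}{Theorem}
\theoremstyle{definition}
  \newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
  \newtheorem{remark}[theorem]{Remark}

\renewcommand{\AA}{\mathbb{A}}
\newcommand{\GG}{\mathbb G}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\m}{\mathfrak{m}}
\renewcommand{\setminus}{\smallsetminus}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}

\begin{document}
\title[Resolving Kummer varieties]{Kummer varieties have resolutions in characteristic two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
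  We resolve the singularities of the quotient of any smooth connected commutative algebraic group of characteristic $p$ by an automorphism of order $p$. In particular, Kummer varieties in characteristic $2$ have log resolutions in every dimension. In dimension at least $3$ these have Kodaira dimension $0$, with the single exception of the superspecial threefold.
\end{abstract}
\maketitle

Let $k$ be an algebraically closed field of characteristic $p>0$. The quotient of a smooth quasi-projective variety by a finite group of order prime to $p$ always has a resolution of singularities \cite{Ber:17,BeRy:19}. For a group of order $p$, the existence of a resolution is an open problem. It is known in dimension at most $3$ \cite{CoPi:09}. In arbitrary dimension, Fan and Li recently resolved the quotients by \emph{linear} actions of $\ZZ/p$ \cite{FaLi:26}, and Posva, R\"osler and Yasuda did the same for linear actions of $\alpha_p$ \cite{PRY:26}.

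Wild actions, however, usually cannot be linearized, even formally. The classical example is the involution $-1$ of an abelian variety $A$ in characteristic $2$, whose quotient is the Kummer variety of $A$. When $A$ is a surface, the singularities were studied by Shioda, Artin and Katsura \cite{Shi:74,Art:75,Kat:78}. They depend on $A$, and the minimal resolution is a K3 surface unless $A$ is supersingular, in which case it is rational. We know of no earlier treatment of all abelian varieties of higher dimension.

Yasuda has suggested that quotients by non-linear actions are a good place to look for a counterexample to resolution \cite[\S9]{Yas:21}. Here we show that no Kummer variety is one, and we find the higher-dimensional form of the dichotomy between K3 and rational surfaces. We call an automorphism of the variety underlying an algebraic group \emph{affine} if it is a group automorphism, its \emph{linear part}, followed by a translation. Every automorphism of an abelian variety is affine.

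\begin{theorem}\label{thm:main}
  Let $A$ be a smooth connected commutative algebraic group over $k$, e.g.~an abelian variety, a torus or a vector space. Let $G$ be a finite group of affine automorphisms of $A$ whose group of linear parts has a normal Sylow $p$-subgroup of order $p$. There is a projective birational morphism $\widetilde X\to A/G$, with $\widetilde X$ smooth, such that
  \begin{enumerate}[{\rm (i)}]
    \item\label{item:iso} it is an isomorphism over the image $X^\circ$ of the locus where $G$ acts freely, and
    \item\label{item:snc} if $G$ has order $p$, then $\widetilde X\setminus X^\circ$ is a simple normal crossings divisor.
  \end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:kummer}
  Let $p=2$ and let $A$ be an abelian variety of dimension $g\ge 3$. Then $A/\{\pm1\}$ has canonical singularities and its resolutions have Kodaira dimension $0$, unless $A$ is a product of three supersingular elliptic curves. In that case the Kodaira dimension is $-\infty$.
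\end{theorem}

As in the linear case \cite{PRY:26,FaLi:26}, we use a weighted blowup to remove the wild part of the singularities. The difficulty is that there is no normal form from which to read off coordinates and weights. We choose them by minimization, in the spirit of \cite{Kem:78,ATW:24}. If a wild point survived the blowup, the weighted normal cone would have a translation symmetry that $A$ does not have, and this symmetry would let us lower the weights.

We use two results from the literature.
\begin{enumerate}
  \item[(KL)] If $\sigma$ is an automorphism of prime order of a regular local ring $S$, and the ideal generated by the elements $\sigma(f)-f$ is principal, then $S^\sigma$ is regular \cite[Theorem 2]{KiLu:13}.
  \item[(D)] Let $\Y$ be a smooth tame stack of finite type over $k$, with a simple normal crossings divisor. There is a sequence of smooth blowups and root stacks after which the coarse space is smooth, and the total transform of the divisor, together with the exceptional divisors, has simple normal crossings image in it. The sequence is functorial for smooth stabilizer-preserving morphisms. See \cite[Theorem 1.2]{Ber:17} for diagonalizable stabilizers and \cite{BeRy:19} in general.
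\end{enumerate}
The morphism of coarse spaces in (D) is projective. By functoriality, it is an isomorphism over the points outside the divisor that have trivial stabilizer.

\begin{notation}\label{not:admissible}
  Suppose $\sigma$ is a group automorphism of $A$ of order $p$, and $H$ is a finite group of group automorphisms which has order prime to $p$ and normalizes $\langle\sigma\rangle$. Let $Z\subsetneq A$ be the reduced fixed locus of $\sigma$. It is a smooth subgroup, possibly disconnected, and $\sigma$ and $H$ act on $B=A/Z$. For formal coordinates $x=(x_1,\dots,x_d)$ on $B$ at $0$, we write $\widehat\OO_{A,0}=k[[z,x]]$, where $z$ is a fixed lift of formal coordinates on $Z$.

  Weights $w\in\RR_{>0}^d$ define a monomial valuation $v$ on $k[[z,x]]$ with $v(z_j)=0$ and $v(x_i)=w_i$. We also write $v$ for the monomial valuation on $k[[x]]\widehat\otimes k[[x]]$ with weights $w$ on each factor. Let $\mu$ be the group law. We say $(x,w)$ is \emph{admissible} if
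  \begin{enumerate}[{\rm (a)}]
    \item\label{item:sigma} $v(\sigma^*f-f)\ge v(f)+1$ for all $f\in k[[z,x]]$,
    \item\label{item:mu} $v(\mu^*f)\ge v(f)$ for all $f\in k[[x]]$, and
    \item\label{item:H} the linear span of the $x_i$ of any given weight is $H$-stable.
  \end{enumerate}
  It suffices to check (\ref{item:sigma}) and (\ref{item:mu}) when $f$ is a coordinate. We set $|w|=w_1+\dots+w_d$.
\end{notation}

For example, let $\sigma=-1$ on a supersingular elliptic curve in characteristic $2$, and let $H$ be trivial. The fixed scheme has length $4$ at $0$, so $\sigma^*x-x$ is a unit times $x^4$, and the weight $1/3$ is admissible.

\begin{proof}[Proof of Theorem \ref{thm:main}]
  After dividing $A$ by the translations in $G$, we may assume $G$ is isomorphic to its group of linear parts. Let $P=\langle\sigma\rangle$ be its Sylow $p$-subgroup. If $\sigma$ has no fixed point, then $A/P$ is smooth and we apply (D) to $[(A/P)/(G/P)]$. Otherwise we take a fixed point as the origin, so that $\sigma$ is a group automorphism. By the Schur--Zassenhaus theorem the group of linear parts is $P\rtimes H$, with $H$ as in Notation \ref{not:admissible}.

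  We begin by producing one admissible pair. Let $M$ be the cotangent space of $B$ at $0$. The subspaces $M_j=(\sigma^*-1)^jM$ are $H$-stable, and $M_p=0$. Choose an $H$-stable complement to $M_{j+1}$ in $M_j$ for $0\le j<p$, lift it $H$-equivariantly to $\widehat\OO_{B,0}$, and give the resulting coordinates weight $p+j$. The linear terms of $\sigma^*x_i-x_i$ and $\mu^*x_i$ satisfy (\ref{item:sigma}) and (\ref{item:mu}), and the other terms have weight at least $2p\ge w_i+1$. Since $\sigma$ fixes $Z$ pointwise, $\sigma^*z_j-z_j$ lies in $(x)$ and has weight at least $1$. So this pair is admissible. Let $s$ be the sum of its weights.

  Next we show that $|w|$ attains its minimum on admissible pairs, and does so at a rational $w$. The ideal $J\subset\widehat\OO_{A,0}$ generated by the elements $\sigma^*f-f$ defines the fixed scheme, so it contains the $N$-th power of the ideal of $Z$ for some $N$. Condition (\ref{item:sigma}) gives $v(J)\ge1$, so every admissible pair has $w_i\ge 1/N$ for all $i$. We may therefore restrict to the rational polytope
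  \[
    \{w\in\RR^d \mid w_i\ge 1/N \text{ for all $i$, and } |w|\le s\}.
  \]
  For fixed $x$, each monomial occurring in $\sigma^*z_j-z_j$, $\sigma^*x_i-x_i$ or $\mu^*x_i$ imposes a rational linear inequality on $w$, which does not depend on its exponents in $z$. The inequality holds on the whole polytope if the degree in the remaining variables is at least $N(s+1)$. Condition (\ref{item:H}), if it can be met at all, imposes some equalities $w_i=w_j$. Thus the admissible $w$ form a rational polytope, and only finitely many polytopes arise as $x$ varies. This proves the claim. Fix a minimizing pair $(x,w)$ with $w$ rational, and an integer $e>0$ such that all $a_i=ew_i$ are integers.

  Now we degenerate $A$ to its weighted normal cone. For $m\in\ZZ$, let $I_m\subseteq\OO_B$ be the ideal which is given at $0$ by $e\,v(f)\ge m$ and is the unit ideal elsewhere. Set
  \[
    \B=\Spec_B\Big(\bigoplus_{m\in\ZZ}I_m\,t^{-m}\Big),\qquad \A=A\times_B\B .
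  \]
  The $I_m$ do not change if the $x_i$ are replaced by sufficiently close algebraic approximations. So over a neighborhood of $0$, the map $\B\to B$ is an \'etale pullback of the map $\AA^{d+1}\to\AA^d$ given by $x_i=t^{a_i}y_i$. Hence $t\colon\A\to\AA^1$ is smooth. Over $t\ne0$ it is $A\times\GG_m$, and its special fiber is
  \[
    \A_0=Z\times\B_0,\qquad \B_0=\Spec R,\qquad R=k[x_1,\dots,x_d],
  \]
  where $R$ is the graded ring of $v$, and we keep the name $x_i$ for the initial form of $x_i$. The grading gives an action of $\GG_m$ on $\A$ that contracts $\A_0$ to $Z\times 0$. By (\ref{item:mu}), the group law extends to $\A\times_{\AA^1}\A\to\A$. It makes $R$ a connected graded bialgebra, hence a Hopf algebra, so $\A_0=Z\times\B_0$ is a product of commutative algebraic groups.

  The ideals $I_m\OO_A$ are preserved by $\sigma$, by $H$, and by translations by points of $Z$. Since $P$ is normal, every element of $G$ sends $0$ into $Z$. Therefore $G$ acts on $\A$, fixing $t$ and commuting with $\GG_m$. Moreover $\sigma$ is the identity modulo $t^e$. At the origin of $\A_0$, in the coordinates $(t,z,y)$, this is condition (\ref{item:sigma}). It follows along $Z\times0$ by translation, and then along $\A_0$ by the $\GG_m$-action. So the operator $t^{-e}(\sigma^*-1)$ induces a vector field $\xi$ on $\A_0$. If $f$ is one of the coordinates $z_j$ or $x_i$, then $\xi(f)$ is the part of $\sigma^*f-f$ of weight exactly $v(f)+1$.

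  The main point is that
  \begin{equation}\label{eq:zeros}
    \xi\text{ vanishes only on }Z\times 0.
  \end{equation}
  Since $\sigma$ respects the group law, we have $d\mu(\xi(a),\xi(b))=\xi(a+b)$ for $a,b\in\A_0(k)$. Hence the zeros of $\xi$ form a closed subgroup, and translation by any zero preserves $\xi$. This subgroup contains $Z\times0$, because $\sigma$ fixes the closure $Z\times\AA^1$ of $Z\times\GG_m$ pointwise. With its reduced structure it is therefore $Z\times U$, for a smooth subgroup $U\subseteq\B_0$. Both $\GG_m$ and $H$ multiply $\xi$ by scalars, so they preserve $U$.

  Suppose $U\ne0$. As $\GG_m$ contracts $U$ to $0$, it has positive dimension. The ring $R^U=k[\B_0/U]$ is smooth and positively graded, so it is a polynomial ring, and $\B_0\to\B_0/U$ is smooth. We can therefore choose homogeneous polynomial generators $(x',x'')$ of $R$ with
  \[
    R^U=k[x'],\qquad k[U]=R/(x')=k[x''],
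  \]
  where $x''$ is non-empty and the spans of $x'$ and $x''$ are $H$-stable. Lifting them $H$-equivariantly to $\widehat\OO_{B,0}$ gives coordinates that define the same valuation $v$, with the same weights up to order. So we may assume $x=(x',x'')$.

  Let $\deg''$ be the weighted degree on $k[[z]][x]$ in which $z$ and $x'$ have degree $0$ and each $x_i$ in $x''$ has degree $w_i$. Consider the coaction $\rho\colon k[[z]][x]\to k[[z]][x]\otimes k[U]$ given by translation. It fixes $z$ and $x'$. By homogeneity, it sends each $x_i$ in $x''$ to $1\otimes x_i$ plus terms of lower degree in $k[U]$. So for any $f$, the number $\deg''f$ is the degree of $\rho(f)$ in the factor $k[U]$. Because $U$ preserves $\xi$, we have $\rho(\xi(f))=(\xi\otimes1)\rho(f)$, and hence
  \begin{equation}\label{eq:xi}
    \deg''\xi(f)\le\deg''f.
  \end{equation}
  If $\Delta$ is the comultiplication of $R$, we also have
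  \begin{equation}\label{eq:Delta}
    \deg''\Delta(x_i)\le\deg''x_i,
  \end{equation}
  where the degree on $R\otimes R$ is the total one. Indeed, $\Delta(x_i)$ lies in $R^U\otimes R^U$ for $x_i$ in $x'$, and is homogeneous of weight $w_i$ for $x_i$ in $x''$.

  Multiply the weights of $x''$ by $1-\epsilon$. This lowers the weight of each monomial by $\epsilon$ times its $\deg''$. We check (\ref{item:sigma}) and (\ref{item:mu}) on coordinates, one monomial at a time. The monomials that met the old bounds with equality are those of $\xi(f)$ and $\Delta(x_i)$, and they meet the new bounds by (\ref{eq:xi}) and (\ref{eq:Delta}). Every other monomial exceeded its old bound by at least $1/e$, and loses at most the fraction $\epsilon$ of its weight. So all of them meet the new bounds once $\epsilon>0$ is small. Condition (\ref{item:H}) still holds. The new pair is thus admissible and has smaller $|w|$. This contradiction proves (\ref{eq:zeros}).

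  Finally we pass to the quotient. Let $\A^\circ=\A\setminus(Z\times\AA^1)$ and $Y=\A^\circ/P$. The group $P$ acts freely where $t\neq0$. By (\ref{eq:zeros}), at every point of $\A^\circ$ with $t=0$ the elements $\sigma^*f-f$ generate the ideal $(t^e)$. So $Y$ is smooth by (KL). The finite map $\A^\circ\to Y$ is then flat, so the divisor $Y_0=V(t)\subset Y$ has a smooth flat cover and is itself smooth.

  The stack $[\A^\circ/\GG_m]$ is the weighted blowup of $A$ along $Z$. It has finite inertia, and its coarse space $X=\Proj_A\bigoplus_{m\ge0}I_m\OO_A$ is projective over $A$. Consequently
  \[
    \Y=[Y/(\GG_m\times G/P)]
  \]
  is a smooth tame stack, and its coarse space $X/G$ is projective over $A/G$. The map $\Y\to A/G$ is an isomorphism over $X^\circ$. Applying (D) to $\Y$ and the smooth divisor $\E=[Y_0/(\GG_m\times G/P)]$ gives $\widetilde X$ satisfying (\ref{item:iso}). If $G=P$, then $\Y\setminus\E=X^\circ$, which gives (\ref{item:snc}).
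\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:kummer}]
  For now, let $p$ be arbitrary, let $A$ be an abelian variety of dimension $g\ge2$, and let $G=P$ be generated by a group automorphism of order $p$ with finitely many fixed points. We keep the notation of the previous proof, so $d=g$. A non-zero invariant $g$-form $\omega$ on $A$ is fixed by $P$. Since $P$ acts freely in codimension $1$, it descends to a generator of the canonical sheaf of $A/P$, and every pluricanonical form on $\widetilde X$ is a constant times a power of $\omega$. So there are two possibilities. Either $\omega$ is regular along every divisorial valuation of $K=k(A/P)$, the singularities are canonical, and $\kappa(\widetilde X)=0$, or else $\kappa(\widetilde X)=-\infty$. We claim that
  \begin{equation}\label{eq:canonical}
    A/P\text{ is canonical}\iff |w|>p-1.
  \end{equation}

  By the \emph{log order} of a top form along a divisor we mean its order of vanishing plus $1$. The form $\Omega=\omega\wedge dt/t$ has log order $a_1+\dots+a_g=e|w|$ along each component of $\A_0$. At the generic point of such a component, choose a regular function $f$ with $\xi(f)\ne0$. As $\xi$ kills the invariants, $f$ generates a residue field extension of degree $p$, and so generates the local ring over that of $Y$. The different is therefore generated by $\prod_{i=1}^{p-1}(f-\sigma^{i*}f)$, which has order $(p-1)e$. Since $t$ is a uniformizer of both local rings, $\Omega$ has log order
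  \[
    e\,(|w|-p+1)
  \]
  along each component of $Y_0$. It is regular elsewhere on $Y$.

  Given a divisorial valuation $\nu$ of $K$ and a rational number $\lambda$, the formula $\nu_\lambda(\sum f_it^i)=\min_i(\nu(f_i)+i\lambda)$ defines a divisorial valuation of $k(Y)=K(t)$. A unimodular monomial change of variables shows that the log order of $\Omega$ along $\nu_\lambda$ is a positive multiple of the log order of $\omega$ along $\nu$.

  Each $\nu$ has a center on the projective variety $X/P=Y/\GG_m$. Over a small affine neighborhood of this center, $Y$ is affine and has a homogeneous unit of non-zero degree. If we choose $\lambda$ so that this unit has value $0$, then $\nu_\lambda$ has a center on $Y$. When $|w|>p-1$, the form $\Omega$ is regular on the smooth variety $Y$, so its log order along $\nu_\lambda$ is positive and $\omega$ is regular along $\nu$. Conversely, the valuation of a component of $Y_0$ is $\GG_m$-invariant and non-trivial on $K$, so it is a multiple of some $\nu_\lambda$. When $|w|\le p-1$, the form $\omega$ has a pole along this $\nu$. This proves (\ref{eq:canonical}).

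  It remains to estimate $|w|$. The ideal $J$ of the fixed scheme at $0$ is generated by the $g$ elements $\sigma^*x_i-x_i$. By (\ref{eq:zeros}), the polynomials $\xi(x_i)$ form a regular sequence, and they are the initial forms of these generators. They have weights $w_i+1$, so the weighted B\'ezout formula shows that the colength of $J$ is
  \[
    \ell=\prod_{i=1}^g\Big(1+\frac1{w_i}\Big).
  \]
  The function $\log(1+1/u)$ is strictly convex for $u>0$. Hence $(1+g/|w|)^g\le\ell$, that is,
  \begin{equation}\label{eq:jensen}
    |w|\ge\frac{g}{\ell^{1/g}-1},
  \end{equation}
  with equality only if all $w_i$ are equal.

  Now let $p=2$ and $\sigma=-1$. The fixed scheme is $A[2]$, so $\ell\le4^g$ and (\ref{eq:jensen}) gives $|w|\ge g/3$. By (\ref{eq:canonical}), the Kummer variety is canonical unless $g=3$, $\ell=4^3$ and $w=(\frac13,\frac13,\frac13)$.

  In that case $A[2]$ is connected, and $J\subseteq\m^4$, where $\m$ is the maximal ideal at $0$. The coordinate ring of a connected finite group scheme is a truncated polynomial ring whose exponents are powers of $2$. Here there are three exponents, each at least $4$, with product $4^3$. So all of them equal $4$, and $A[2]$ is the kernel of the square of Frobenius. For the Dieudonn\'e module $D$ this says $FVD=F^2D$, so $VD=FD$. Thus $A$ has $a$-number $3$, and is a product of supersingular elliptic curves by \cite[Theorem 2]{Oor:75}. Conversely, for such a product the weights $(\frac13,\frac13,\frac13)$ are admissible, by the example after Notation \ref{not:admissible}. The minimum of $|w|$ is then at most $1$, and (\ref{eq:canonical}) gives $\kappa(\widetilde X)=-\infty$.
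\end{proof}

\begin{remark}
  For any $p$, an automorphism $\sigma$ of order $p$ of an abelian variety, fixing $0$ and only finitely many other points, has $\ell\le\deg(\sigma-1)=p^{2g/(p-1)}$. By (\ref{eq:canonical}) and (\ref{eq:jensen}), the quotient is canonical if $g>(p-1)(p^{2/(p-1)}-1)$. The right side is less than $7$ for $p\le13$, and less than $(p-1)/2\le g$ for $p\ge17$. So in dimension $g\ge7$ all such quotients are canonical, whatever the characteristic.
\end{remark}

\begin{remark}
  Yasuda asks whether the stringy motive of a log terminal quotient by a non-linear action is rational, and whether it satisfies Poincar\'e duality in the proper case \cite[\S9]{Yas:21}. Both follow from the existence of a log resolution \cite[\S\S5--6]{Yas:21}, so both hold for the log terminal quotients in Theorem \ref{thm:main}(\ref{item:snc}). We do not settle the resolution problem for arbitrary actions of $\ZZ/p$, since the group law is essential in the proof of (\ref{eq:zeros}). Nor do we treat groups whose linear part has a larger or non-normal Sylow $p$-subgroup.
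\end{remark}

\end{document}
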